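\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumerate}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Observation}

\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\MM}{\mathcal{M}}

\title{The Two-Sided Game of Googol and an Optimal Single-Sample\\ Prophet Secretary Inequality for Combinatorial Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The two-sided game of Googol models online selection with one sample from each of $n$ unknown distributions. We study it for combinatorial auctions. There are $m$ items and $n$ cards, one per bidder, and an adversary writes a valuation on each side of every card. A fair coin determines the side of each card that faces up. The cards are turned over in random order, and each time the player must irrevocably give a bundle to the bidder, whose true valuation is the one just revealed.

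For XOS valuations we give an algorithm that obtains a fraction $1-1/e$ of the expected optimal welfare. No online algorithm can guarantee more, even if the bidders are i.i.d.\ and their distribution is known. Hence a single sample per bidder already gives the optimal prophet secretary inequality for XOS combinatorial auctions. The algorithm runs in expected polynomial time with demand queries, a model in which $1-1/e$ is also the best possible offline ratio.

The algorithm rests on two devices. Cards that have been turned over keep turning virtually, at exactly the rate at which new cards are revealed. In addition, a Poisson alarm bars the waiting bidders from the items that their samples are currently winning. Together they make every item available at time $t$ with probability exactly $e^{-t}$, whatever the current valuation profile is.

This identity holds for every offline allocation rule. As an application, any Bayesian incentive compatible mechanism for additive or unit-demand bidders can be run online from one sample, keeping its incentives and exactly a fraction $1-1/e$ of its welfare and revenue.
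\end{abstract}

\section{Introduction}

In the \emph{two-sided game of Googol}, introduced by Correa, Cristi, Epstein and Soto \cite{CCES20}, an adversary writes a number on each side of $n$ cards. For every card, a fair coin decides which side faces up. A player looks at the $n$ visible numbers and then turns the cards over in uniformly random order. She may keep one hidden number, at the moment it is revealed. Correa et al.\ showed that she can obtain a fraction $0.635$ of the expected maximum hidden number.

This paper concerns the same game when there are many items to allocate. Each card represents a bidder, and each of its sides carries a valuation over bundles of items. When a card is turned over, the player gives that bidder some of the remaining items. The goal is to maximize the welfare measured with the hidden valuations. We consider XOS (fractionally subadditive) valuations, a class that contains the submodular, budget-additive and unit-demand ones. The original game is the case of one item.

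The problem belongs to the theory of prophet inequalities. Krengel and Sucheston \cite{KS77} proved that a gambler who inspects independent random variables with known distributions can obtain half of their expected maximum. Feldman, Gravin and Lucier \cite{FGL15} extended this factor to combinatorial auctions with XOS bidders. When arrivals are in uniformly random order one speaks of the \emph{prophet secretary} problem, for which Esfandiari et al.\ \cite{EHLM15} obtained $1-1/e$ with one item. Ehsani et al.\ \cite{EHKS18} showed that $1-1/e$ also holds for XOS bidders. Larger factors are now known for one item \cite{CHLT25,FJWX26} and for unit-demand bidders \cite{CHLT25}. For XOS bidders, however, Esfandiari and Hajiaghayi \cite{EH26} recently proved that $1-1/e$ cannot be improved, even in the i.i.d.\ case.

All these algorithms use knowledge of the distributions. Azar, Kleinberg and Weinberg \cite{AKW14} proposed to replace it by a single sample from each one, and the basic question since then has been how much this costs. Under adversarial order it costs nothing for one item \cite{RWW20} or for a matroid constraint \cite{ABHHMS26}. Random order has been harder. For one item, the number of samples that is known to give the optimal ratio up to $\varepsilon$ grows as $\varepsilon\to0$ \cite{CZ24}. With $n$ samples of an i.i.d.\ instance one can guarantee $0.671$ \cite{CCES24} but not more than $\ln 2$ \cite{CDFS19}, which is below the ratio $0.745$ available with a known distribution. There is also a loss when the objective is the probability of picking the maximum \cite{NV23,L26}.

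For combinatorial auctions the gap has been much wider. D\"utting et al.\ \cite{DKLRS24} gave the first constant single-sample guarantee for XOS bidders in adversarial order, $1/576$, and Chawla and Dang \cite{CD26} improved it to $1/(6\sqrt3)$. In random order, the secretary algorithm of Kesselheim et al.\ \cite{KRTV13}, whose analysis applies to XOS bidders, obtains $1/e$ without using the samples at all. Closest to our work, Marinkovic, Soto and Verdugo \cite{MSV24} consider bidders who want at most $k$ items. They obtain $1/(k+1)$ in random order from one sample per bidder, and $(1-e^{-k})/k$ for i.i.d.\ bidders. For $k=1$, that is, for edge-weighted bipartite matching, these factors are $1/2$ and $1-1/e$. To our knowledge, no single-sample guarantee above $1/2$ was known for non-identical bidders, even in this special case.

Any guarantee for the two-sided game transfers to the single-sample prophet secretary problem. It suffices to draw the two sides of card $i$ independently from the distribution of bidder $i$. The visible side is then her sample and the hidden side is her valuation.

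\subsection{Our results}

Our main result determines the value of the two-sided game of Googol with XOS valuations: it is exactly $1-1/e$. Consequently, the optimal ratio for the XOS prophet secretary problem is $1/e$ with no samples \cite{KRTV13,CDFS19} and $1-1/e$ with one sample per bidder, and neither more samples nor the distributions themselves improve it. Our algorithm is efficient given demand queries. With polynomially many queries, $1-1/e$ is the best ratio even for an offline algorithm that has all valuations at hand \cite{DNS10,F09}.

We derive this from an exact statement that does not involve values. Take any offline rule that maps valuation profiles to feasible, possibly fractional, allocations. We show how to follow the rule online, so that the probability that a given bidder has a given valuation and receives a given item is exactly $1-1/e$ times the offline probability. The rule may be arbitrarily sensitive, in the sense that changing one valuation may change the owner of every item. This generality is useful because optimal XOS allocations can be very unstable.

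The starting point is to give each arriving bidder her share in an offline solution for a profile that contains her. This idea appears in \cite{KRTV13,MSV24}, and for one item in the moving window algorithms of \cite{CCES20}. It is not enough by itself. Consider one item and two cards with values $(1,1)$ and $(M,0)$, and suppose that we use the currently visible profile. The value $M$ is collected only if it is hidden and its card comes first, so the ratio tends to $1/2$ as $M$ grows.

With known distributions there is a standard remedy. One uses a fresh profile for every bidder, which makes the requests independent. Then a request made at time $t\in[0,1]$, by a bidder who requests the item with probability $x$, is kept with probability $e^{-tx}$ \cite{LS18}. Dughmi, Livanos and Nuti \cite{DLN26} recently showed that, for independent requests, one sample of each request suffices for the optimal factor. In our setting the requests are not independent. They are all computed from the same samples, so the event that a bidder needs an item can be strongly correlated with the event that it is already gone.

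We remove this correlation exactly. The algorithm maintains a working profile in which revealed cards keep changing sides, at a rate that makes them evolve just like cards that have not been revealed. Each waiting bidder is also barred from an item at the rate at which her sample is winning it. The probabilities that an item is still available to a \emph{set} of waiting bidders then satisfy a closed linear system, whose solution does not depend on the profile. Maintaining a reference profile with an exact distributional invariant is also the theme of Abdi et al.\ \cite{ABHHMS26}. Their updates use the fact that changing one weight alters a greedy matroid basis by at most one exchange, and no such property is available here.

Finally, because the probabilities are exact, the same algorithm turns offline mechanisms for additive or unit-demand bidders into online ones without affecting Bayesian incentive compatibility.

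Table~\ref{tab:summary} places our bounds among the known ones. We do not improve the constant for a single item, where $1-1/e$ is not optimal, and for general XOS bidders our algorithm is not a truthful mechanism.

\begin{table}[t]
\centering
\small
\begin{tabular}{|l|c|c|c|}
\hline
Instance & No samples & One sample per bidder & Known distributions\\
\hline
One item & $\alpha=1/e$ & $0.635$ \cite{CCES20} $\le\alpha\le\ln 2$ \cite{CDFS19} & $0.690$ \cite{FJWX26} $\le\alpha\le 0.724$ \cite{GMS23}\\
\hline
Unit-demand & $\alpha=1/e$ & $1/2$ \cite{MSV24} $<1-1/e$ [*] $\le\alpha$ & $0.641$ \cite{CHLT25} $\le\alpha$\\
\hline
XOS & $\alpha=1/e$ & $\alpha=1-1/e$ [*] & $\alpha=1-1/e$ \cite{EHKS18,EH26}\\
\hline
\end{tabular}
\caption{Bounds on the optimal ratio $\alpha$ for independent bidders arriving in random order. The first column follows from \cite{KRTV13,CDFS19}. The guarantees marked [*] are new.}
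\label{tab:summary}
\end{table}

\subsection{Preliminaries and notation}

\paragraph{Formal problem statement.}
There are $m$ items and $n$ cards. Card $i$ carries two valuations $v_i^0,v_i^1:2^{[m]}\to\mathbb{R}_{\ge0}$. A \emph{profile} is a vector $z\in\{0,1\}^n$. We write $v^z=(v_1^{z_1},\dots,v_n^{z_n})$, and $z\oplus i$ for the profile obtained from $z$ by changing coordinate $i$. The sides facing up form a uniformly random profile $U$, and the sides facing down form the opposite profile $D$.

The player first sees $v^U$. The cards are then flipped in a uniformly random order, independent of $U$. When card $i$ is flipped, the player sees $i$ and $v_i^{D_i}$, and irrevocably gives bidder $i$ a bundle $T_i$ disjoint from the earlier ones. We also say that bidder $i$ \emph{arrives}. The welfare is $\sum_i v_i^{D_i}(T_i)$, and the benchmark is $\E(\OPT(v^D))$, where $\OPT$ is the largest welfare of a family of disjoint bundles.

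A valuation $v$ is \emph{XOS} if it is the maximum of finitely many additive functions with non-negative coefficients. Taking a function that attains the maximum at a bundle $S$, we get numbers $a_j\ge0$ such that
\begin{equation}\label{eq:xos}
v(S)=\sum_{j\in S}a_j\qquad\text{and}\qquad v(T)\ge\sum_{j\in T}a_j\quad\text{for all }T\subseteq S.
\end{equation}

\paragraph{Allocation rules.}
An \emph{allocation rule} $y$ is a function that assigns to each list of $n$ valuations one probability distribution over bundles per bidder, so that every item is used at most once in expectation. Given the cards, let $y_{i,S}(z)$ be the probability of bundle $S$ for bidder $i$ when the rule is applied to $v^z$, and set
\[
x_{ij}(z)=\sum_{S\ni j}y_{i,S}(z),\qquad x_{0j}(z)=1-\sum_{i=1}^n x_{ij}(z)\ge0,\qquad \val_y(z)=\sum_{i,S}y_{i,S}(z)\,v_i^{z_i}(S).
\]
Thus $x_{0j}(z)$ is the part of item $j$ that is left unassigned. Choosing an optimal allocation, with ties broken in a fixed way, is one such rule. The player can evaluate $y$ at $z$ as soon as she has seen the valuations in $v^z$.

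\paragraph{Random arrival times.}
The player draws $n$ independent uniform numbers in $(0,1)$ and regards the $k$-th smallest as the time of the $k$-th flip. Since the order is uniformly random, the resulting times $\tau_1,\dots,\tau_n$ of cards $1,\dots,n$ are independent and uniform, and they are independent of $U$. Card $i$ is \emph{waiting} at time $t$ if $\tau_i>t$. A waiting card is flipped at rate
\[
h(t)=\frac1{1-t}.
\]

\section{The algorithm and statement of our results}\label{sec:alg}

Fix an allocation rule $y$. We describe the two ingredients of the algorithm and then put them together. All random choices below are made independently of each other and of $U$ and $\tau_1,\dots,\tau_n$.

\paragraph{Virtual flips.}
The player keeps a \emph{working profile} $Z(t)$, which starts at $Z(0)=U$. For each card $i$ she draws a Poisson process of intensity $h$ on $[0,1)$, and calls its points in $(\tau_i,1)$ the \emph{virtual flips} of the card. Coordinate $Z_i$ changes at the real flip $\tau_i$ and at every virtual flip. We take $Z$ to be right-continuous, so $Z_i(\tau_i)=D_i$. At every time $t$ the player has seen all the valuations in $v^{Z(t)}$. Virtual flips never alter a bundle that has been given.

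\paragraph{The alarm.}
An alarm rings at the points of a Poisson process of rate $1$ on $[0,1)$. When it rings, each bidder loses the right to the items that the rule currently assigns to her, and unassigned items are withdrawn. In particular, a waiting bidder can lose an item because her \emph{sample} is winning it.

\paragraph{The algorithm $\ALG(y)$.}
Initially all items are \emph{open} and no bidder is \emph{barred} from any item. Events are processed in order of time.
\begin{enumerate}
\item When the alarm rings at time $t$, draw for each item $j$ an owner in $\{0,1,\dots,n\}$, choosing $\ell$ with probability $x_{\ell j}(Z(t))$. If the owner is $0$, close item $j$. Otherwise, bar the owner from item $j$ for good.
\item When card $i$ is flipped at time $\tau_i$, let $O_i$ be the set of open items from which bidder $i$ is not barred. We say that these items are \emph{offered} to her. Draw a bundle $S_i$ with probabilities $y_{i,S}(Z(\tau_i))$, give her $T_i=S_i\cap O_i$, and close the items of $T_i$.
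\end{enumerate}
Only open items are given, so the bundles are disjoint. An item of $S_i$ from which bidder $i$ is barred is not closed by her request. We also write $\ALG(y)$ for the welfare obtained.

\medskip
Our results are the following. The first one holds for arbitrary valuations.

\begin{restatable}{thm}{ProbThm}\label{thm:prob}
For any instance, any allocation rule $y$, and every bidder $i$, item $j$, profile $z$ and time $t\in(0,1)$,
\[
\PP\big(j\in O_i\mid \tau_i=t,\ Z(\tau_i)=z\big)=e^{-t}.
\]
Consequently, $\PP\big(Z(\tau_i)=z,\ j\in T_i\big)=(1-1/e)\,2^{-n}x_{ij}(z)$.
\end{restatable}

\begin{restatable}{thm}{WelfareThm}\label{thm:welfare}
There is an allocation rule $y^*$ such that, for any instance of the two-sided game of Googol with XOS valuations,
\[
\E(\ALG(y^*))\ge\Big(1-\frac1e\Big)\,\E(\OPT(v^D)).
\]
The algorithm runs in expected polynomial time with demand queries. The same guarantee holds for the prophet secretary problem with XOS bidders and one sample per bidder. In both problems $1-1/e$ is the best possible ratio.
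\end{restatable}

\begin{restatable}{thm}{MechThm}\label{thm:mech}
Let $\MM$ be a Bayesian incentive compatible offline mechanism for independent bidders. Suppose that the bidders are additive, or that they are unit-demand and $\MM$ gives at most one item to each. Then there is a Bayesian incentive compatible online mechanism for random arrival order, using only $\MM$ and one sample per bidder, whose expected welfare and revenue are exactly $1-1/e$ times those of $\MM$.
\end{restatable}

We close the section with the properties of the working profile that we need. The first one explains the choice of the intensity $h$: a card changes sides at the same rate whether or not it is waiting.

\begin{lem}[Working profile lemma]\label{lem:profile}
\leavevmode
\begin{enumerate}[(a)]
\item The sets of times at which $Z_1,\dots,Z_n$ change are independent Poisson processes of intensity $h$ on $[0,1)$, and they are independent of $U$.
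\item For every $i$, the profile $Z(\tau_i)$ is uniform in $\{0,1\}^n$ and independent of $\tau_i$.
\item For $s<t<1$, the number of changes of a given coordinate in $(s,t]$ is odd with probability $\frac12\big(1-(\frac{1-t}{1-s})^2\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\PP(\tau_i>t)=1-t=\exp(-\int_0^t h)$, so $\tau_i$ has the law of the first point of a Poisson process of intensity $h$. Given its first point, the rest of such a process is a Poisson process of intensity $h$ on the remaining interval, and this is how the virtual flips were defined. This proves (a). Given the times of all real and virtual flips, $Z(\tau_i)$ is obtained from the uniform vector $U$ by changing a fixed set of coordinates, which proves (b). For (c), the number of changes is Poisson with mean $\lambda=\ln\frac{1-s}{1-t}$, and such a variable is odd with probability $(1-e^{-2\lambda})/2$.
\end{proof}

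\section{The probability of being offered an item}\label{sec:prob}

In this section we prove the exact formula on which the other results rest.

\ProbThm*

The difficulty lies in conditioning on the whole profile. To see this, take one item and two cards with values $(1,0)$ and $(M,0)$, where $M>1$, and let the rule assign the item to the largest value if it is positive. Suppose that we keep the alarm but omit the virtual flips, and condition on the second card arriving at time $t$ with working profile $(1,M)$. With probability $t$ the first card has already arrived and revealed its $1$, and then the item is closed. So the item is offered with probability only $1-t$. With several items, a bidder may need a given item only in profiles of this kind.

The plan of the proof is as follows. The chance that the item is offered to one waiting bidder depends on the rate at which the others take it. That rate depends on the chance that the item is available to two waiting bidders at once, and so on. We therefore consider all sets of waiting bidders together. In Lemma~\ref{lem:system} we show that the corresponding probabilities obey a closed system of linear differential equations, and in Lemma~\ref{lem:solution} we solve it.

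Fix an item $j$ for the rest of the section and write $x_\ell(z)=x_{\ell j}(z)$. By definition,
\begin{equation}\label{eq:sum}
x_0(z)+x_1(z)+\dots+x_n(z)=1\qquad\text{for every profile }z.
\end{equation}
Let $W(t)$ be the set of waiting cards and $K(t)$ the set of bidders barred from $j$ at time $t$. The \emph{state} at time $t$ consists of $Z(t)$, $W(t)$, $K(t)$ and the status of $j$, open or closed. The bundles $S_\ell$ affect the state only through the events $\{j\in S_\ell\}$. Hence, by Lemma~\ref{lem:profile}(a), the state is a Markov chain on a finite set. From a state with profile $z$ at time $t$, it has the following transitions.
\begin{enumerate}[(T1)]
\item For each card $\ell$, at rate $h(t)$, the profile becomes $z\oplus\ell$ and $\ell$ leaves $W$ if it was there. If $\ell$ was in $W\setminus K$ and the item was open, then the item closes with probability $x_\ell(z\oplus\ell)$. In all other cases its status does not change.
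\item For each bidder $\ell\in[n]$, at rate $x_\ell(z)$, bidder $\ell$ is added to $K$.
\item At rate $x_0(z)$, the item closes.
\end{enumerate}
The rates are continuous on $[0,1)$, so the state probabilities are differentiable there and satisfy the Kolmogorov forward equations.

For $B\subseteq[n]$ and a profile $z$, let $\XX(B,z)$ be the set of states in which the profile is $z$, the item is open, and $B\subseteq W\setminus K$. Define
\[
F_B(t,z)=\PP\big(\text{the state at time $t$ belongs to }\XX(B,z)\big).
\]

\begin{lem}\label{lem:system}
For every $B\subseteq[n]$ and every profile $z$ we have $F_B(0,z)=2^{-n}$ and, for $t\in[0,1)$,
\begin{equation}\label{eq:system}
\begin{split}
\frac{d}{dt}F_B(t,z)={}&-\Big(n\,h(t)+x_0(z)+\sum_{\ell\in B}x_\ell(z)\Big)F_B(t,z)\\
&+h(t)\sum_{\ell\in[n]\setminus B}\Big(F_B(t,z\oplus\ell)-x_\ell(z)\,F_{B\cup\{\ell\}}(t,z\oplus\ell)\Big).
\end{split}
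\end{equation}
\end{lem}

\begin{proof}
At time $0$ the profile is uniform, all cards are waiting, nobody is barred and the item is open. This gives the initial condition. The derivative of $F_B(t,z)$ is the flow of probability into $\XX(B,z)$ minus the flow out of it.

The chain leaves $\XX(B,z)$ in exactly three ways: some card changes sides, a bidder in $B$ is barred, or transition (T3) occurs. From every state of $\XX(B,z)$ the total rate of these transitions is $n\,h(t)+x_0(z)+\sum_{\ell\in B}x_\ell(z)$. This gives the first line of \eqref{eq:system}.

Now consider a transition into $\XX(B,z)$ from outside. The set $W\setminus K$ can only shrink, and a closed item stays closed. So before the transition the item was open and $B\subseteq W\setminus K$, and it is the profile that was different from $z$. The transition is therefore of type (T1), for some card $\ell$, and it starts in $\XX(B,z\oplus\ell)$. Moreover $\ell\notin B$, since a card is not waiting after it changes sides.

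Fix $\ell\notin B$. The flow out of $\XX(B,z\oplus\ell)$ due to card $\ell$ changing sides is $h(t)F_B(t,z\oplus\ell)$. All of it enters $\XX(B,z)$, except for the part in which the item closes. The item can close only if $\ell\in W\setminus K$ beforehand, that is, only from the states in $\XX(B\cup\{\ell\},z\oplus\ell)$. From those states it closes with probability $x_\ell(z)$, because the new profile is $z$. The part to be subtracted is thus $h(t)\,x_\ell(z)F_{B\cup\{\ell\}}(t,z\oplus\ell)$. Summing over $\ell\notin B$ gives the second line of \eqref{eq:system}.
\end{proof}

\begin{lem}\label{lem:solution}
For every $B\subseteq[n]$, every profile $z$ and every $t\in[0,1)$,
\[
F_B(t,z)=2^{-n}(1-t)^{|B|}e^{-t}.
\]
\end{lem}

\begin{proof}
The equations \eqref{eq:system}, over all pairs $(B,z)$, form a finite linear system with continuous coefficients on $[0,1)$. It has a unique solution with the given initial values. So it suffices to check that the functions $G_B(t)=2^{-n}(1-t)^{|B|}e^{-t}$, which do not depend on $z$, are a solution. Clearly $G_B(0)=2^{-n}$. For $\ell\notin B$ we have $h(t)G_{B\cup\{\ell\}}(t)=G_B(t)$. Substituting in the right-hand side of \eqref{eq:system} we get
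\begin{align*}
&\Big(-n\,h(t)-x_0(z)-\sum_{\ell\in B}x_\ell(z)+(n-|B|)\,h(t)-\sum_{\ell\in[n]\setminus B}x_\ell(z)\Big)G_B(t)\\
&\qquad=\Big(-|B|\,h(t)-\sum_{\ell=0}^n x_\ell(z)\Big)G_B(t)
=\Big(-\frac{|B|}{1-t}-1\Big)G_B(t),
\end{align*}
where the last step uses \eqref{eq:sum}. This is the derivative of $G_B(t)$.
\end{proof}

The computation shows the role of each part of the algorithm. A bidder outside $B$ ends the availability of the item by arriving and taking it. A bidder in $B$ does so through the alarm, and so does the unassigned part of the item. Each of them acts at a rate equal to its share, so the total rate is $1$ no matter how the rule divides the item. The virtual flips are what allows us to write $F_B(t,z\oplus\ell)$ in \eqref{eq:system} without asking whether card $\ell$ is waiting.

\begin{proof}[Proof of Theorem~\ref{thm:prob}]
The time $\tau_i$ is independent of all other sources of randomness, and what happens before time $t$ is the same for all values $\tau_i\ge t$. Also, almost surely no other event takes place at the fixed time $t$. Hence the law of the state just before time $t$, given $\tau_i=t$, is the law of the state at time $t$ given $\tau_i>t$.

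We have $Z(\tau_i)=z$ and $j\in O_i$ if and only if the state just before $\tau_i$ belongs to $\XX(\{i\},z\oplus i)$. Every state in this set has card $i$ waiting. Lemma~\ref{lem:solution} therefore gives
\[
\PP\big(Z(\tau_i)=z,\ j\in O_i\mid\tau_i=t\big)=\frac{F_{\{i\}}(t,z\oplus i)}{\PP(\tau_i>t)}=2^{-n}e^{-t}.
\]
By Lemma~\ref{lem:profile}(b), $\PP(Z(\tau_i)=z\mid\tau_i=t)=2^{-n}$, and the first claim follows. Given $\tau_i=t$ and $Z(\tau_i)=z$, the bundle $S_i$ is independent of $O_i$ and contains $j$ with probability $x_{ij}(z)$. Integrating over $t$, with $\int_0^1e^{-t}\,dt=1-1/e$, we obtain the second claim.
\end{proof}

\section{Maximizing the expected welfare}\label{sec:welfare}

We now turn to the main result.

\WelfareThm*

The proof has three parts. We first compare $\ALG(y)$ with the value of an arbitrary rule $y$. We then choose the rule and bound the running time. Last, we recall the matching upper bound.

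\subsection{Analysis for an arbitrary rule}

\begin{lem}\label{lem:value}
If all valuations are XOS then, for every allocation rule $y$,
\[
\E(\ALG(y))\ge\Big(1-\frac1e\Big)\,\E(\val_y(D)).
\]
\end{lem}

\begin{proof}
Fix a bidder $i$ and condition on $\tau_i=t$, $Z(\tau_i)=z$ and $S_i=S$. Since $Z_i(\tau_i)=D_i$, her true valuation is $v_i^{z_i}$. Let $(a_j)_{j\in S}$ be the numbers given by \eqref{eq:xos} for this valuation and the bundle $S$. Given the time and the profile, $S_i$ is independent of $O_i$. So by Theorem~\ref{thm:prob} each item still belongs to $O_i$ with probability $e^{-t}$, and
\[
\E\big(v_i^{D_i}(T_i)\mid\tau_i=t,\ Z(\tau_i)=z,\ S_i=S\big)\ge\sum_{j\in S}a_j\,e^{-t}=e^{-t}\,v_i^{z_i}(S).
\]
By Lemma~\ref{lem:profile}(b), removing the conditioning yields
\[
\E\big(v_i^{D_i}(T_i)\big)\ge\int_0^1e^{-t}\,dt\cdot\sum_z2^{-n}\sum_S y_{i,S}(z)\,v_i^{z_i}(S).
\]
Summing over $i$ gives $(1-1/e)\sum_z2^{-n}\val_y(z)$. The lemma follows because $D$ is uniform.
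\end{proof}

In particular, any offline $\beta$-approximation algorithm gives an online ratio of $\beta(1-1/e)$. Fractional rules allow us to avoid the factor $\beta$.

\subsection{The choice of the rule}

For valuations $v_1,\dots,v_n$, the \emph{configuration linear program} is
\[
\max\Big\{\sum_{i,S}y_{i,S}\,v_i(S)\ :\ \sum_S y_{i,S}=1\ \ \forall i,\qquad \sum_i\sum_{S\ni j}y_{i,S}\le1\ \ \forall j,\qquad y\ge0\Big\}.
\]
Its value is at least $\OPT(v_1,\dots,v_n)$. A \emph{demand query} to $v$ with prices $(p_j)_{j\in[m]}$ returns a bundle maximizing $v(S)-\sum_{j\in S}p_j$. For rational values of polynomial encoding length, an optimal solution with polynomial support can be computed deterministically in polynomial time with demand queries \cite{BN09,DNS10}. Let $y^*$ be the rule that returns this solution, with ties in the queries broken in a fixed way. For arbitrary real values, let $y^*$ return any fixed optimal solution. As usual, we count drawing a uniform or exponential variable, and an arithmetic operation on it, as one step.

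\begin{lem}\label{lem:time}
$\ALG(y^*)$ can be implemented with $n+1$ solutions of the configuration linear program in expectation, plus expected polynomial additional work.
\end{lem}

\begin{proof}
The algorithm uses the working profile, and evaluates the rule, only at the $n$ arrivals and at the rings of the alarm. The expected number of rings is $1$. There is no need to generate the virtual flips themselves. Between two consecutive times $s<t$ at which the profile is used, each card that arrived by time $s$ changes its side independently with the probability in Lemma~\ref{lem:profile}(c). A card arriving at time $t$ changes to its hidden side, and waiting cards do not change. The remaining work at each of these times is polynomial.
\end{proof}

\subsection{The upper bound}

The following result is due to Esfandiari and Hajiaghayi \cite{EH26}. We recall their construction so that the proof of Theorem~\ref{thm:welfare} is complete.

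\begin{lem}[\cite{EH26}]\label{lem:upper}
For every $\varepsilon>0$ there is an instance with i.i.d.\ XOS bidders in which every online algorithm, even knowing the distribution, obtains at most $1-1/e+\varepsilon$ times the expected optimal welfare.
\end{lem}

\begin{proof}
Each bidder has a uniformly random type in $[N]$. There is one item for each function $f$ that selects an element $f(A)\in A$ from every $n$-element set $A\subseteq[N]$. Let $m$ be the number of items. For $a\in A$ let $C(a,A)=\{f:f(A)=a\}$, and give type $a$ the XOS valuation $v_a(S)=\max_{A\ni a}|S\cap C(a,A)|/m$. The welfare is never more than $1$.

With probability at least $1-n^2/N$ the $n$ types are distinct and form a set $A$. Then the bundles $C(a,A)$, $a\in A$, give welfare $1$.

For an online algorithm, let $a_k$ be the $k$-th type to arrive, and let $A_k\ni a_k$ attain the maximum for the bundle she receives. The set $A_k$ is determined before the later types are drawn. So with probability at least $1-n^3/N$ no later type lies in an earlier set $A_k$, and then $A_1,\dots,A_n$ are distinct. In that case the welfare is at most $|\bigcup_k C(a_k,A_k)|/m=1-(1-1/n)^n$, because a uniformly random $f$ makes independent selections from distinct sets. Letting $N\to\infty$ and then $n\to\infty$ proves the lemma.
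\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:welfare}]
We have $\val_{y^*}(z)\ge\OPT(v^z)$ for every $z$, so the guarantee for the two-sided game follows from Lemma~\ref{lem:value}. The running time follows from Lemma~\ref{lem:time}.

For the single-sample problem with distributions $\DD_1,\dots,\DD_n$, draw $v_i^0$ and $v_i^1$ independently from $\DD_i$, and draw $U$ independently of them. Then $v^U$ and $v^D$ are independent and both have law $\DD_1\times\dots\times\DD_n$, so they can serve as the samples and the true valuations. Applying the guarantee to each realization of the cards and taking expectations gives the ratio $1-1/e$.

By the same argument, a larger ratio for the two-sided game would give a larger ratio for the single-sample problem. This is ruled out by Lemma~\ref{lem:upper}, since an algorithm that knows the distribution can generate its own samples.
\end{proof}

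\begin{obs}
The guarantee extends to the divisible items studied by Chawla and Dang \cite{CD26}. There, for each valuation $v$ and each vector of shares $q\in[0,1]^m$, there are numbers $a_j\ge0$ with $v(q)=\sum_ja_jq_j$ and $v(q')\ge\sum_ja_jq'_j$ for all $q'\le q$. Given a rule that divides each item among the bidders, identify the item with $[0,1)$, represent the shares by consecutive subintervals, and treat each point as an indivisible item. By Theorem~\ref{thm:prob}, a bidder arriving at time $t$ receives in expectation a fraction $e^{-t}$ of each of her shares, conditionally on the profile. The proof of Lemma~\ref{lem:value} then applies unchanged.
\end{obs}

\section{Strategic bidders}\label{sec:mech}

In this section valuations are private, and each bidder reports one when she arrives. The samples are still drawn from the true distributions $\DD_1,\dots,\DD_n$. A mechanism is \emph{Bayesian incentive compatible} if a bidder who knows only her own valuation maximizes her expected utility, value minus payment, by reporting it, provided that the others report truthfully.

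\MechThm*

\paragraph{The online mechanism.}
For each list of reports, let $y$ give the distribution of each bidder's bundle under $\MM$, and let $p_i$ be the expected payment of bidder $i$. Then $y$ is an allocation rule. We run $\ALG(y)$ on the cards that show the sample on the visible side and the report on the hidden side, and we charge bidder $i$ the amount $e^{-\tau_i}\,p_i(v^{Z(\tau_i)})$.

\begin{proof}[Proof of Theorem~\ref{thm:mech}]
Fix a bidder $i$, her true valuation $v$, her report $\hat v$ and her sample, and suppose that the others are truthful. Condition on the two valuations on each of the other cards, but not on which one is the sample. Consider the instance in which card $i$ carries the sample on side $0$ and $\hat v$ on side $1$. Our mechanism behaves as $\ALG(y)$ does on this instance, conditioned on $D_i=1$. This is the event $Z_i(\tau_i)=1$.

By Lemma~\ref{lem:profile}(b) and Theorem~\ref{thm:prob}, given this event and $\tau_i=t$, the other coordinates of $Z(\tau_i)$ are uniform, and given their values each item is offered to bidder $i$ with probability exactly $e^{-t}$. Under either hypothesis of the theorem, $v$ is additive on the subsets of any bundle that $\MM$ can give her. So, given $\tau_i=t$ and $Z(\tau_i)=z$, her expected value and her payment are
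\[
e^{-t}\sum_S y_{i,S}(z)\,v(S)\qquad\text{and}\qquad e^{-t}\,p_i(v^z).
\]
Now average over $z$ and over the other cards. The valuations of the other bidders in $v^z$ become independent draws from their distributions. Hence her expected value and payment are $e^{-t}$ times those that she would have in $\MM$ with valuation $v$ and report $\hat v$.

Integrating over $t$, her expected utility is $1-1/e$ times her expected utility in $\MM$, for every report. So truthful reporting remains optimal. Taking $\hat v=v$, averaging over $v$ and summing over the bidders gives the claims on welfare and revenue.
\end{proof}

For unit-demand bidders we may take $\MM$ to be the VCG mechanism, which needs no knowledge of the distributions. In this case we can charge a bidder the VCG price of her assigned item if she receives it, and nothing otherwise. By Theorem~\ref{thm:prob} her expected payment is unchanged, and a truthful bidder never pays more than her value. We thus obtain a Bayesian incentive compatible and ex post individually rational mechanism for edge-weighted online bipartite matching in random order, with ratio $1-1/e$, from one sample per bidder.

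\begin{thebibliography}{99}
\small

\bibitem{ABHHMS26} H.~Abdi, K.~Banihashem, M.~Hajiaghayi, Z.~Huang, D.~Mittal, and S.~Singla. As easy as rank one: Optimal algorithms for matroid secretary and single-sample matroid prophet. arXiv:2611.08869, 2026.

\bibitem{AKW14} P.~D. Azar, R.~Kleinberg, and S.~M. Weinberg. Prophet inequalities with limited information. In \emph{SODA}, 2014.

\bibitem{BN09} L.~Blumrosen and N.~Nisan. On the computational power of demand queries. \emph{SIAM Journal on Computing}, 39(4), 2009.

\bibitem{CD26} S.~Chawla and T.~Dang. Single-sample prophet inequalities: A combinatorial to single-item reduction. arXiv:2610.03660, 2026.

\bibitem{CHLT25} Z.~Chen, Z.~Huang, D.~Li, and Z.~G. Tang. Prophet secretary and matching: The significance of the largest item. In \emph{SODA}, 2025.

\bibitem{CCES20} J.~Correa, A.~Cristi, B.~Epstein, and J.~A. Soto. The two-sided game of Googol and sample-based prophet inequalities. In \emph{SODA}, 2020. arXiv:1907.06001.

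\bibitem{CCES24} J.~Correa, A.~Cristi, B.~Epstein, and J.~A. Soto. Sample-driven optimal stopping: From the secretary problem to the i.i.d.\ prophet inequality. \emph{Mathematics of Operations Research}, 2024. arXiv:2011.06516.

\bibitem{CDFS19} J.~Correa, P.~D\"utting, F.~Fischer, and K.~Schewior. Prophet inequalities for i.i.d.\ random variables from an unknown distribution. In \emph{EC}, 2019.

\bibitem{CZ24} A.~Cristi and B.~Ziliotto. Prophet inequalities require only a constant number of samples. In \emph{STOC}, 2024.

\bibitem{DNS10} S.~Dobzinski, N.~Nisan, and M.~Schapira. Approximation algorithms for combinatorial auctions with complement-free bidders. \emph{Mathematics of Operations Research}, 35(1), 2010.

\bibitem{DLN26} S.~Dughmi, V.~Livanos, and P.~Nuti. Optimal contention resolution from samples. arXiv:2611.08673, 2026.

\bibitem{DKLRS24} P.~D\"utting, T.~Kesselheim, B.~Lucier, R.~Reiffenh\"auser, and S.~Singla. Online combinatorial allocations and auctions with few samples. In \emph{FOCS}, 2024.

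\bibitem{EHKS18} S.~Ehsani, M.~Hajiaghayi, T.~Kesselheim, and S.~Singla. Prophet secretary for combinatorial auctions and matroids. In \emph{SODA}, 2018.

\bibitem{EH26} H.~Esfandiari and M.~Hajiaghayi. Prophet secretary for matroids and XOS valuations: A separation at $1-1/e$ and a $0.6767$ guarantee for i.i.d.\ weights. arXiv:2611.06891, 2026.

\bibitem{EHLM15} H.~Esfandiari, M.~Hajiaghayi, V.~Liaghat, and M.~Monemizadeh. Prophet secretary. In \emph{ESA}, 2015.

\bibitem{F09} U.~Feige. On maximizing welfare when utility functions are subadditive. \emph{SIAM Journal on Computing}, 39(1), 2009.

\bibitem{FGL15} M.~Feldman, N.~Gravin, and B.~Lucier. Combinatorial auctions via posted prices. In \emph{SODA}, 2015.

\bibitem{FJWX26} Y.~Feng, Y.~Jin, X.~Wu, and X.~Xiang. Mean-only prophet inequalities. arXiv:2610.24711, 2026.

\bibitem{GMS23} G.~Giambartolomei, F.~Mallmann-Trenn, and R.~Saona. Prophet inequalities: Separating random order from order selection. Preprint, 2023.

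\bibitem{KRTV13} T.~Kesselheim, K.~Radke, A.~T\"onnis, and B.~V\"ocking. An optimal online algorithm for weighted bipartite matching and extensions to combinatorial auctions. In \emph{ESA}, 2013.

\bibitem{KS77} U.~Krengel and L.~Sucheston. Semiamarts and finite values. \emph{Bulletin of the American Mathematical Society}, 83, 1977.

\bibitem{LS18} E.~Lee and S.~Singla. Optimal online contention resolution schemes via ex-ante prophet inequalities. In \emph{ESA}, 2018.

\bibitem{L26} D.~Li. Exact tightness for single-sample max-prob prophet secretary and the two-sided game of Googol. arXiv:2611.40588, 2026.

\bibitem{MSV24} J.~Marinkovic, J.~A. Soto, and V.~Verdugo. Online combinatorial assignment in independence systems. In \emph{IPCO}, 2024.

\bibitem{NV23} P.~Nuti and J.~Vondr\'ak. Secretary problems: The power of a single sample. In \emph{SODA}, 2023.

\bibitem{RWW20} A.~Rubinstein, J.~Z. Wang, and S.~M. Weinberg. Optimal single-choice prophet inequalities from samples. In \emph{ITCS}, 2020.

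\end{thebibliography}

\end{document}
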